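\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\ty}{\tilde y}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\Ae}{A_{\rm edge}}
\newcommand{\Ab}{A_{\rm bulk}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Matrix eigenvalue model: the exact growth rate\\ of the $1/N$ expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the optimal constant in the factorial growth of the free-energy coefficients of the matrix eigenvalue model, for every $\beta>0$ and any number of cuts. It is a distance in the flat metric of the spectral curve. The bound holds for every noncritical real polynomial potential and is attained for almost every one.
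\end{abstract}

\section{Introduction}

The $1/N$ expansion of eigenvalue integrals is well understood term by term. A diagrammatic solution of the Hermitian model was found in \cite{E} and became the topological recursion of \cite{EO}. Chekhov and Eynard \cite{CE} extended it to an arbitrary power $2\beta$ of the Vandermonde determinant and gave a formula for every coefficient $\mathcal F_{k,l}$ of the multicut free energy. Borot and Guionnet \cite{BG} proved that the integral has such an asymptotic expansion.

Much less is known about the series as a whole. Its coefficients are expected to grow as $r!/A^r$, where $A$ is the action for the tunneling of one eigenvalue \cite{Da,Sh}. This prediction was worked out and tested numerically for one cut in \cite{MSW} and for several cuts in \cite{SV,MM}. The splitting of actions caused by $\beta\ne1$ was described in \cite{AMP}. The closest general theorem is that of Borot, Eynard, and Giacchetto \cite{BEG}, who improved on \cite{E19} and proved a bound $C^rr!$ for the topological recursion on any regular curve. For the eigenvalue model this covers $\beta=1$, and they leave the optimal $C$ open. Finer results exist for special curves: for Painlev\'e I \cite{Ka}, for the Gaussian curve at any $\beta$ \cite{FO}, and, as regards Borel summability, for the six Painlev\'e curves \cite{ALM}.

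We determine the optimal constant for the whole model of \cite{CE} with real noncritical polynomial potentials. For $\beta=1$ it is the predicted instanton action. For $\beta\ne1$ a second action, which joins two double points through the interior of a cut, competes with it and can be smaller. Our result concerns the exponential rate. We do not compute instanton prefactors or prove Borel summability.

We use the differential equation for a degenerate insertion, familiar in this setting from \cite{ACDKV}. Playing the two degenerate insertions against each other is an idea of Teschner \cite{Te}. We apply it to a limit of the recursion in which the order tends to infinity.

The plan is as follows. Section~\ref{s:model} contains the definitions and the theorem. In Sec.~\ref{s:ric} we obtain a Riccati equation, and in Sec.~\ref{s:limit} we study its infinite-order limit. This gives the growth of the gradient of the free energy in Sec.~\ref{s:bounds}, and we integrate the gradient in Sec.~\ref{s:free}. The upper bound for $\beta=1$ needs one more argument, given in Sec.~\ref{s:herm}.

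\section{The eigenvalue model at large orders}\label{s:model}

Consider
\begin{equation}\label{model}
\int\prod_{i=1}^Ndx_i\,|\Delta(x)|^{2\beta}e^{-\frac\beta h\sum_iV(x_i)}=e^{-\mathcal F},\qquad
V(x)=\sum_{j=1}^{m+1}t_jx^j,\quad m\ge2,\quad h=\frac{t_0}N,
\end{equation}
with $S_i/h$ eigenvalues near the $i$th of $n$ cuts, where $S_i>0$ and $\sum S_i=t_0$. Up to terms independent of $V$, we have $h^2\mathcal F/\beta\sim F=\sum_rh^rF_r$. In the notation of \cite{CE},
\[
F_r=\sum_{2k+l=r}(-\ep_1\ep_2)^k(\ep_1+\ep_2)^l\mathcal F_{k,l},\qquad(\ep_1,\ep_2)=(1,-1/\beta).
\]
The resolvent $h\langle\sum_i(x-x_i)^{-1}\rangle$ has an expansion $W=\sum_rh^rW_r$ of the same form. Both $F_r$ and $W_r$ are symmetric homogeneous polynomials of degree $r$ in $\ep_1,\ep_2$, and we allow these parameters to be complex. Put
\[
Y=V'-2W_0=M\ty,\qquad \ty^2=\prod_{\alpha=1}^{2n}(x-\mu_\alpha),\qquad \cD=\bigcup_{i=1}^n[\mu_{2i-1},\mu_{2i}],
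\]
where $M$ is a polynomial of degree $m-n$. We call the $\mu_\alpha$ \emph{edges} and the zeros of $M$ \emph{nodes}, and we denote the set of nodes by $\cN$.

A real configuration is \emph{regular} if the cuts are disjoint, $M\ne0$ on $\cD$, and the density $\Im Y(x+i0)/2\pi$ is positive inside each cut. We fix $m$, $n$, the $S_i$, and the sign of $t_{m+1}$. The regular configurations then form a manifold $\cU$ with local coordinates $t_j$. The sign of $\Im\ty$ alternates from cut to cut, so \emph{every gap contains a node}. In particular, $\cN$ is never empty.

We write $\oint$ for the counterclockwise integral $\oint d\xi/2\pi i$ around $\cD$, and $\delta_f$ for the derivative in the direction $V\to V+\eta f$ at fixed $S_i$. Let $f_z(\xi)=1/(z-\xi)$. We use the following known facts.

\smallskip\noindent
(I) \cite{CE,BG} The coefficients $F_r$ and $W_r$ extend holomorphically to potentials that are holomorphic near $\cD$ and close to a regular one. Each $W_r$ is holomorphic off the cuts, vanishes at infinity, and has the integral $S_i\delta_{r0}$ around the $i$th cut. Moreover, $\delta_fF_r=\oint fW_r$, and
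\begin{equation}\label{loop}
W(x)^2+(\ep_1+\ep_2)hW'(x)+\ep_1\ep_2h^2\,\delta_{f_z}W(x)\big|_{z=x}=\oint\frac{V'(\xi)W(\xi)}{x-\xi}.
\end{equation}

\noindent
(II) \cite{E,EO} The function $\delta_{f_z}W_0(x)$ is given, up to sign, by the Bergman kernel at $x$ and the point opposite to $z$ on the curve $\ty^2=\prod(x-\mu_\alpha)$. If $\ep_1+\ep_2=0$, then all the functions $\delta_{f_{z_1}}\cdots\delta_{f_{z_s}}W_r(x)$ with $r+s\ge2$ are meromorphic on this curve, with poles only at the edges.

\smallskip
Let $d$ be the distance in $\mathbb C$ defined by the metric $|Y\,dx|$, and set
\[
\Ae=d(\partial\cD,\cN),\qquad \Ab=2\,d(\cD,\cN),\qquad
A=\begin{cases}\Ae,&\beta=1,\\ \min(\Ae,\Ab),&\beta\ne1.\end{cases}
\]

\begin{theorem}
Let $\beta>0$ and $R_\beta=\min(1,\beta)\,A$. There are constants $c_r$, $r\ge3$, independent of the potential, such that at every point of $\cU$
\begin{equation}\label{main}
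\limsup_{r\to\infty}\Bigl(\frac{|F_r-c_r|}{r!}\Bigr)^{1/r}\le\frac1{R_\beta}.
\end{equation}
Equality holds at Lebesgue almost every point of $\cU$. At every point, $R_\beta$ is the supremum of the numbers $c$ for which $\sup_rc^r|F_r-c_r|/r!$ is bounded on some complex neighborhood.
\end{theorem}

The loop equation determines $F_r$ only up to a constant. The constant $c_r$ will be the limit of $F_r$ as the cuts shrink to points. For one cut it is the Gaussian value.

We make two normalizations. First, the terms $x^{-1}$ and $x^{-2}$ of \eqref{loop} give $\oint V'W_r=\oint\xi V'W_r=0$ for $r\ge2$. So $F_r$, like $A$, is invariant under increasing affine changes of $x$. Unless stated otherwise, we take $t_m=0$, $|t_{m+1}|=1$, and $t=(t_1,\dots,t_{m-1})$. Second, by symmetry and homogeneity, we replace the physical parameters with
\begin{equation}\label{eps}
\ep_1=1,\qquad\ep_2=-\min(\beta,1/\beta),
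\end{equation}
which replaces $R_\beta$ with $A$.

Let $\varrho(t)$ be the supremum of the numbers $c$ for which $\sup_rc^r|\nabla F_r|/r!$ is bounded on a complex neighborhood of $t$. This function is lower semicontinuous. Most of the proof consists in showing that
\begin{equation}\label{core}
\varrho=A\quad\text{on }\cU.
\end{equation}

We use the following standard facts \cite{Kl} about a sequence of plurisubharmonic functions that is locally uniformly bounded above. Its upper limit becomes plurisubharmonic, or $-\infty$, after upper semicontinuous regularization. The regularization changes it only on a pluripolar set, whose real points form a null set. A continuous upper bound for the upper limit holds, up to any positive error, uniformly on compact sets for large indices (Hartogs' lemma).

\section{Inserting a logarithm. Riccati equation}\label{s:ric}

\subsection{Deriving the equation}

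Let $\ell_z(\xi)=\log(z-\xi)$, so that $\partial_z\ell_z=f_z$. Let $W^z$ be the series $W$ for the potential $V+\ep_2h\ell_z$, re-expanded in $h$. Define
\[
G(z)=\frac{F(V+\ep_2h\ell_z)-F(V)}{\ep_2h}=\sum_rh^rG_r(z),\qquad u(z)=G'(z)=W^z(z)=\sum_rh^ru_r(z).
\]
Adding a locally constant function to $\ell_z$ changes only $G_0$, and it does so by a quantity independent of $t$. Hence $\nabla G_0$ and all $G_r$ with $r\ge1$ are single-valued and holomorphic on $\mathbb C\setminus\cD$, and they vanish at infinity. Put
\[
k_x(\xi)=\frac{V'(x)-V'(\xi)}{x-\xi},\qquad P(x)=\oint k_xW,\qquad D=\sum_{j=1}^{m-1}\bigl([\xi^j]k_x\bigr)\frac\partial{\partial t_j}.
\]
The operator $D$ identifies covectors in $t$ with polynomials in $x$ of degree at most $m-2$, and $P_r=DF_r$ for $r\ge1$.

We write \eqref{loop} for $W^z$ at $x=z$. Since $u'=\partial_xW^z+\ep_2h\delta_{f_z}W^z$ there, the left-hand side is $u^2+\ep_1hu'+\ep_2h\partial_xW^z$. The right-hand side is $V'u-\oint k_zW^z+\ep_2h\partial_xW^z$, and $\oint k_zW^z=P+\ep_2hDG$. Therefore $u^2+\ep_1hu'-V'u+P+\ep_2hDG=0$. That is, $u_0=W_0$ and
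\begin{equation}\label{rec}
Yu_r=P_r+\ep_1u_{r-1}'+\ep_2DG_{r-1}+\sum_{i=1}^{r-1}u_iu_{r-i},\qquad r\ge1.
\end{equation}
Exchanging $\ep_1$ and $\ep_2$ gives a second solution $u^*,G^*$, \emph{with the same} $P$.

We often use the following remark.

\smallskip\noindent
(III) If $\deg p\le m-2$ and $p/Y$ has no poles at the nodes and no periods around the cuts, then $p=0$. Indeed, $p\,dx/Y$ is then a holomorphic differential with zero $A$-periods.

\smallskip\noindent
So the $m-1$ linear conditions that $u_r$ have no such poles or periods determine $P_r$ from the other terms on the right of \eqref{rec}.

\subsection{Continuing through the cuts}

Let $\Sigma$ be the affine curve $\ty^2=\prod(x-\mu_\alpha)$. Take its covering associated with the image of $\pi_1(\mathbb C\setminus\cD)$. The physical sheet $\mathbb C\setminus\cD$ embeds in this covering. We add the point $\infty$ of that sheet and call the result $\tS$. The metric $|Y\,dx|$ lifts to $\tS\setminus\{\infty\}$.

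Let $\cS\subset\tS$ consist of all points over the edges and, if $\ep_1+\ep_2\ne0$, all points over the nodes that lie outside the physical sheet.

\begin{lemma}\label{l:mer}
For $r\ge1$, the function $u_r$ is meromorphic on $\tS$ with poles only in $\cS$.
\end{lemma}

\begin{proof}
Call a function of several variables on the physical sheet \emph{tame} if it continues meromorphically along all paths in the corresponding power of $\Sigma$, with poles only where $Y$ vanishes at a variable or two variables have the same projection.

Sums, products, and derivatives of tame functions are tame. So is the restriction to a diagonal, or to a fixed value of one variable, if the physical branch is regular there. The integral in one variable around a cut is also tame: when a moving pole crosses the contour, we add its residue, which is tame.

Let $\mathcal W$ be the resolvent for $V+\sum_{j=1}^s\nu_j\ell_{z_j}$, expanded in $h$ and $\nu$. The right-hand side of \eqref{loop} becomes
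\[
V'(x)\mathcal W(x)-\oint k_x\mathcal W+\sum_j\nu_j\frac{\mathcal W(x)-\mathcal W(z_j)}{x-z_j}.
\]
The term $\delta_{f_z}\mathcal W$ is obtained by adding one more insertion $\nu_0\ell_z$ and applying $\partial_{\nu_0}\partial_z$ at $\nu_0=0$. Thus the coefficient of $h^r\nu^\alpha$ in $\mathcal W$, for $r+|\alpha|>0$, equals $(p+Q)/Y$. Here $Q$ is built from coefficients with smaller $r+|\alpha|$, and $\deg p\le m-2$. By (III), the coefficients of $p$ are linear combinations of the periods of $Q/Y$ and the derivatives of $Q$ at the nodes. By induction, simultaneously for all $s$, every coefficient is tame.

Taking $s=1$ and $z_1=x$ shows that $u_r$ is tame. It is single-valued and holomorphic on the physical sheet, which proves the lemma for $\ep_1+\ep_2\ne0$. Finally, $u_r(x)$ is a finite sum of integrals of $\delta_{f_{z_1}}\cdots\delta_{f_{z_s}}W_{r-s}(x)$ with each $z_j$ running from $\infty$ to $x$. If $\ep_1+\ep_2=0$, these are regular at all nodes by (II).
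\end{proof}

\subsection{A rough bound}

For nearby values of $t$, we identify compact subsets of $\tS\setminus\cS$ through the coordinate $x$. By \eqref{rec}, the $u_r$ are jointly holomorphic in $(x,t)$ there.

\begin{lemma}\label{l:rough}
We have $(1+|x|^2)|u_r|+|\nabla F_r|\le C^rr!$ for $r\ge1$, locally uniformly in $x\in\tS\setminus\cS$ and $t$. The bound on $\nabla F_r$ is also locally uniform in $\ep_1,\ep_2$.
\end{lemma}

\begin{proof}
We use Nagumo's norms. Let $K\subset\tS\setminus\cS$ be a connected compact set that contains the exterior of thin neighborhoods of the cuts, and a disk around each zero of $Y$ that it meets. For $0<s\le1$ and small fixed $\eta$, let $\|u\|_s$ be the supremum of $(1+|x|^2)|u|$ over the product of the $(2-s)\eta$-neighborhoods of $K$ (in the spherical metric) and of $t$. Put $N_r=\sup_ss^r\|u_r\|_s$.

The primitive $G_r$, taken along paths of bounded spherical length, is bounded by $C\|u_r\|_s$. We estimate $u'_{r-1}$ and $DG_{r-1}$ by Cauchy's inequality between $s(1-1/r)$ and $s$. We then estimate $P_r$ by (III) and divide by $Y$, using the maximum principle near its zeros. This gives
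\[
N_r\le CrN_{r-1}+C\sum_{i=1}^{r-1}N_iN_{r-i},\qquad r\ge2.
\]
So $N_r/r!$ is bounded by a solution of $n_r=Cn_{r-1}+C\sum n_in_{r-i}$, whose generating function is algebraic.
\end{proof}

\section{Passing to infinite order}\label{s:limit}

\subsection{Weights and limit equations}\label{ss:weights}

In this section $\ep_1,\ep_2$ are complex, with $|\ep_1|,|\ep_2|\le1$. Fix $t^0\in\cU$, a connected relatively compact open set $\Omega\subset\tS$ containing $\infty$, and a number $0<\rho<d(\Omega,\cS)$. Distances are measured at $t^0$.

Put $s(x)=d(x,\Omega)$ and $\chi=\varphi(s)$. Here $\varphi\ge0$ is nonincreasing, has Lipschitz constant less than $1$, satisfies $\varphi(0)=\rho$, and has compact support in $[0,d(\Omega,\cS))$. We choose $\varphi$ constant near $0$ and near the values of $s$ at the zeros of $Y$. Thus $\chi=\rho$ on a connected \emph{plateau} $\{s<\sigma_0\}$. A set $\{\sigma_1<s<\sigma_2\}$ on which $\chi$ is constant will be called a \emph{band}.

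Choose a complex ball $B$ around $t^0$ so small that, for $t\in B$, the support of $\chi$ avoids $\cS$, the zeros of $Y$ stay in the plateau or in bands, and
\begin{equation}\label{slope}
|d\chi|\le\theta\,|Y\,dx|\qquad\text{with a fixed }\theta<1.
\end{equation}
Let $T\subset B$ be the compact closure of an open set, and let $\omega:T\to[0,\rho]$ be smooth. Define $\Phi=\chi\omega/\rho$ and
\[
H_r=\frac{(1+|x|^2)(|u_r|+|u_r^*|)\,\Phi^r+|\nabla F_r|\,\omega^r}{r!},\qquad m_r=\sup_{x,\ t\in T}H_r.
\]
By Lemma~\ref{l:rough}, $\limsup m_r^{1/r}$ is finite, and $H_r$ is bounded near any point where $\omega=0$. The terms of $H_r$ with $u,u^*$ are also bounded wherever $\Phi$ is below a fixed positive threshold.

We examine the following situation:
\begin{equation}\label{bad}
H_r\text{ is uniformly bounded for }t\text{ near }\partial T,\qquad\limsup m_r^{1/r}>1.
\end{equation}
Multiplying $\omega$ by a constant in $(0,1]$, we can arrange that the upper limit lies in $(1,2)$. We let $r\to\infty$ through the indices with $m_r=\max_{i\le r}m_i$. For a sequence $X_r$ and fixed $j\ge0$, we write
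\[
[X]_j=\frac{X_{r-j}}{(r-j)!\,m_r}.
\]
The quadratic term of \eqref{rec} is negligible in this normalization. Indeed, with $k=r-j$, its weighted size is at most $2\sum_{1\le i\le k/2}m_i/\binom ki$. This tends to zero by dominated convergence, because $\binom ki\ge2^i$.

Let $t^{(r)}$ tend to an interior point $t$ of $T$ with $\omega(t)>0$. On the plateau, consider
\[
\omega(t^{(r)})^{r-j}\,[G]_j(x,t^{(r)}+\tau/r),\qquad\omega(t^{(r)})^{r-j}\,[\nabla F]_j(t^{(r)}+\tau/r),
\]
with $G$ continued from $\infty$. Along a subsequence they converge locally uniformly for all $j$. The limits are entire in $\tau$ and bounded by $C|e^{-\ell\cdot\tau}|$, where $\ell=2\,\partial\log\omega(t)$ and $\partial$ is the holomorphic gradient. By Liouville's theorem they equal $g_j(x)e^{-\ell\cdot\tau}$ and $v_je^{-\ell\cdot\tau}$, with $g_j$ and $v_j$ bounded in $j$.

The term $\ep_1u'_{r-1}$ disappears in this limit by Cauchy's inequality. Let $p_j$ be the polynomial corresponding to $v_j$. Then \eqref{rec} becomes
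\begin{equation}\label{lim}
Yg_j'=p_j-\ep_2\,q\,g_{j+1},\qquad g_j(\infty)=0,\qquad q=2D\omega(t).
\end{equation}
The limits $g_j^*$ of $G^*$ satisfy the same equations with $\ep_1$ in place of $\ep_2$.

\subsection{Controlling $u$ by the free energy}

\begin{lemma}\label{l:control}
In the situation \eqref{bad}, $\sup_T\omega^{r-j}|[\nabla F]_j|$ fails to tend to zero for some $j$.
\end{lemma}

\begin{proof}
Suppose that all these quantities tend to zero. Put
\[
\kappa(\sigma)=\sup_j\ \limsup_r\ \sup_{s(x)\le\sigma,\ t\in T}(1+|x|^2)\,|[u]_j|\,\Phi^{r-j}\ \le1.
\]
We show that $\kappa\equiv0$. The same argument applies to $u^*$, and the case $j=0$ then contradicts the definition of $m_r$. Points near $\partial T$ and points where $\Phi$ is below the threshold do not contribute, since $m_r\to\infty$.

In every limit \eqref{lim} we now have $p_j=0$. Iterating gives $|g_j|\le C(\int_\infty^x|q\,dx/Y|)^k/k!$ for all $k$, so $g_j=0$. Thus $\kappa(\sigma)=0$ for $\sigma<\sigma_0$. Suppose that $\sigma_*=\sup\{\sigma:\kappa(\sigma)=0\}$ is finite.

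Assume first that the level $s=\sigma_*$ lies in a band. Following a shortest path to $\Omega$ shows that each component of the band meets $\{s<\sigma_*\}$. For any sequence $t^{(r)}$, the functions $[u]_j\Phi^{r-j}$ are bounded and holomorphic in $x$ on the band. Their limits vanish on an open subset of each component, and hence identically. This contradicts the choice of $\sigma_*$.

Otherwise $|Y|$ is bounded below on $\{|s-\sigma_*|\le\eta\}$ for small $\eta$. Let $\bar\kappa=\sup_{\sigma<\sigma_*+\eta}\kappa(\sigma)$. Take contributing points $(x^{(r)},t^{(r)})\to(x,t)$ with $\sigma_*\le s(x)<\sigma_*+\eta$, and pass to limits
\[
\psi_j(\zeta)=\lim\ \Phi(x^{(r)},t^{(r)})^{r-j}\,[u]_j(x^{(r)}+\zeta/r,\ t^{(r)}).
\]
By \eqref{slope}, these are entire functions with $|\psi_j|\le e^{\Lambda|\zeta|}$, where $\Lambda=\theta|Y|/\chi$. Here $Y,\chi,\Phi$ are evaluated at $(x,t)$. Equation \eqref{rec} becomes
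\[
Y\psi_j=\ep_1\Phi\,\psi_{j+1}'+e_j,
\]
where $e_j$ is the limit of the term $\ep_2DG$.

To bound $e_j$, we compute $G_{r-j-1}$ at $x^{(r)}+\zeta/r$ by integrating along a shortest path to $\Omega$ and then inside the plateau to $\infty$. The weight $\chi$ does not decrease along this path. In our normalization, the part with $s\le\sigma_*-\eta$ contributes $o(1)$. The remaining part has length $O(\eta)$ and contributes at most $C\eta\bar\kappa$. We then apply Cauchy's inequality in $t$ on a ball of radius $1/r$, on which $\omega^r$ varies by a bounded factor. This gives $|e_j(\zeta)|\le C\eta\bar\kappa\,e^{\Lambda|\zeta|}$, with $C$ independent of $j$, $\eta$, and the chosen points.

An entire function bounded by $e^{\Lambda|\zeta|}$ has $k$th derivative at $0$ bounded by $3\sqrt{k+1}\,\Lambda^k$. Since $|\ep_1|\Phi\Lambda/|Y|\le\theta$, we can iterate the equation and obtain
\[
|\psi_j(0)|=\Bigl|\frac1Y\sum_{k\ge0}\Bigl(\frac{\ep_1\Phi}Y\Bigr)^ke^{(k)}_{j+k}(0)\Bigr|\le C'\eta\bar\kappa.
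\]
Hence $\bar\kappa\le C''\eta\bar\kappa$. For small $\eta$ this forces $\bar\kappa=0$, again contradicting the choice of $\sigma_*$.
\end{proof}

\subsection{Comparing the two insertions}

\begin{proposition}\label{p:comp}
{\rm(a)} Let $t\in B$ and $c<\min(\rho,\varrho(t))$. Then
\[
(1+|x|^2)(|u_r|+|u_r^*|)\,(c\chi/\rho)^r/r!
\]
is bounded uniformly in $r$, in $x$, and in a neighborhood of $t$.

{\rm(b)} Let $\Omega$ lie in the physical sheet and contain $\cN$ and a loop around each cut, for all $t\in B$. Let $\omega<\rho$ on $T$ and $\omega<\varrho$ on $\partial T$. Assume one of the following:
\begin{itemize}
\item $\ep_1/\ep_2$ is not real;
\item $\ep_1=-\ep_2\ne0$, and $M$ does not divide $D\omega$ at any point where $\omega>0$.
\end{itemize}
Then $\omega\le\varrho$ on $T$.
\end{proposition}

\begin{proof}
(a) Take $c<c'<\min(\rho,\varrho(t))$ and a ball $T$ of radius $\eta$ around $t$ on which $c'^r|\nabla F_r|/r!$ is bounded. Put $\omega(t')=c'(1-|t'-t|^2/\eta^2)$. Lemma~\ref{l:control} excludes \eqref{bad}, so $\limsup m_r^{1/r}\le1$. This gives the claim.

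(b) By (a), $H_r$ is bounded near $\partial T$. It is enough to exclude \eqref{bad}. The hypotheses are unaffected by the rescaling of $\omega$ made there. If \eqref{bad} holds, Lemma~\ref{l:control} provides a limit \eqref{lim} in which some $p_j\ne0$. All $g_j$ and $g_j^*$ are single-valued and holomorphic on $\Omega$. If $q=0$, this contradicts (III). So $q\ne0$.

The vector $v_je^{-\ell\cdot\tau}$ is a limit of gradients. Therefore $v_j$ is proportional to $\ell$, and $p_j=a_jq$ with a bounded nonzero sequence $a_j$. Put
\[
I(x)=\int_\infty^x\frac{q\,dx}Y,\qquad E(w)=\sum_{k\ge1}a_{k-1}\frac{w^k}{k!}.
\]
The function $E$ is entire and nonconstant. Iterating \eqref{lim} gives
\[
-\ep_2g_0=E(-\ep_2I),\qquad-\ep_1g_0^*=E(-\ep_1I).
\]
So both compositions are single-valued and holomorphic on $\Omega$.

Near a multiple pole of $q/Y$, the branches of $I$ take all sufficiently large values, which would make $E$ bounded. So all poles of $q/Y$ in $\Omega$ are simple. A period $\Pi$ of $I$ gives $E$ the two periods $\ep_1\Pi$ and $\ep_2\Pi$.

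If $\ep_1/\ep_2$ is not real, it follows that every $\Pi$ vanishes. Then $q/Y$ has neither poles nor periods, contrary to (III).

If $\ep_1=-\ep_2$, then $q/Y$ has a pole at some node, by hypothesis. Near it, $I=\alpha\log\zeta$ in a local coordinate $\zeta$, with $\alpha\ne0$. Hence $E$ is bounded on two opposite half-planes and is periodic in the direction of their boundaries. So $E$ is bounded, a contradiction.
\end{proof}

\section{Calculating the growth of the gradient}\label{s:bounds}

\subsection{Flat geometry of the curve}\label{ss:geom}

\emph{Distances.} The metric $|Y\,dx|$ on $\mathbb C$ is complete and flat, with cone angles greater than $2\pi$. It is therefore CAT(0) \cite{BH}. Local geodesics are the unique shortest paths and can be prolonged indefinitely. The distance to a point is convex, and projection onto a closed convex set does not increase distances.

Complex conjugation is an isometry, so $\mathbb R$ is a geodesic and the closed upper and lower half-planes are convex. Since each gap contains a node, distinct cuts are at distance at least $2\Ae$. For $0<\rho_2\le\rho_1<\Ae$, put
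\begin{equation}\label{Omega}
\Omega=\{x:\ d(x,\partial\cD)>\rho_1,\ d(x,\cD)>\rho_2\}\cup\{\infty\}.
\end{equation}
Its complement consists of $n$ disjoint compact sets. Each of them retracts onto its cut along geodesics, so it is contractible and does not separate the sphere. Hence $\Omega$ is connected and contains a loop around each cut.

\smallskip\noindent
\emph{Periods.} Let $z_i=\int_{\mu_{2i}}^{\mu_{2i+1}}Y\,dx$, $1\le i<n$. A variation of $t$ gives an odd differential $\delta Y\,dx$ that is holomorphic on $\Sigma$, has no periods around the cuts, and satisfies $\delta Y=\delta V'+O(x^{-2})$. If also $\delta z=0$, it is exact:
\begin{equation}\label{iso}
\delta Y=(a\ty)',\qquad a\text{ a polynomial},\quad\deg a<m-n.
\end{equation}
Since $\dim\ker dz\ge m-n$, every such $a$ occurs, and $z$ is a submersion.

The choice $a=x-b$ splits a multiple node $b$. When the nodes are simple, \eqref{iso} changes the integral of $Y\,dx$ from an edge to $b$ by $a(b)\ty(b)$. These integrals, one for each node, and the $z_i$ are thus local coordinates.

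Let $w$ be a primitive of $Y$ on the closed upper half-plane. In these coordinates we see that the following properties hold on a dense subset of $\cU$, whose points we call \emph{generic}. The nodes are simple, and for each node $b$ with $\Im b\ge0$:
\begin{itemize}
\item $\Re(w(b)-w(\mu))\ne0$ for all edges $\mu$;
\item the numbers $|w(b)-w(\mu)|$ are distinct, and, if $b$ is not real, they differ from all the numbers $2|\Re(w(b)-w(\mu'))|$.
\end{itemize}

\noindent
\emph{Stretching.} The trajectories $\Re w=\mathrm{const}$ through the zeros of $Y^2$ include the cuts. They divide the plane into finitely many flat strips and half-planes \cite{St}, which we call \emph{cells}. Take a union of cells that is symmetric under conjugation, and replace $w$ on it by $\lambda\Re w+i\Im w$, with $\lambda\ge1$.

By the measurable Riemann mapping theorem with parameters \cite{AB}, the new flat structure is that of a real holomorphic quadratic differential $Y_\lambda^2dx^2$ on $\mathbb C$. Its zeros have the original orders and depend continuously on $\lambda$. A quasiconformal map is H\"older at infinity, so the area of $\{|x|<R\}$ grows polynomially, and $Y_\lambda^2$ is a polynomial. The lengths $2\pi S_i$ of the cuts are unchanged.

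Taking $V_\lambda'$ to be the polynomial part of $Y_\lambda$, we obtain a continuous path in $\cU$. Lengths do not decrease along this path, so neither do $\Ae$ and $\Ab$.

\subsection{The upper bound}\label{ss:upper}

Let $\rho<\rho_1<\min(\Ae,\Ab)$, and take \eqref{Omega} with $\rho_2=\rho_1/2$. Then $\cN\subset\Omega$. A path from $\Omega$ to $\cS$ either ends over an edge, or passes over $\cD$ and ends over a node. So
\[
d(\Omega,\cS)\ge\min\bigl(\rho_1,\ \tfrac12\rho_1+\tfrac12\Ab\bigr)>\rho.
\]
Apply Proposition~\ref{p:comp}(b) with $\omega=c(1-|t-t^0|^2/\eta^2)$, where $c<\rho$ and $\eta$ is small and independent of $\ep_1,\ep_2$. By homogeneity, for $\ep_1=1$ and nonreal $\ep_2$ we obtain
\[
\limsup_r\frac1r\log\frac{|\nabla F_r(t)|}{r!}\le\log\frac{\max(1,|\ep_2|)}{\omega(t)}.
\]
The functions on the left are subharmonic in $\ep_2$ and locally uniformly bounded above, by Lemma~\ref{l:rough}. The submean inequality and Fatou's lemma extend the bound to real $\ep_2$. Hartogs' lemma makes it locally uniform in $t$. Thus, for the parameters \eqref{eps},
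\begin{equation}\label{upper}
\varrho\ge\min(\Ae,\Ab)\quad\text{on }\cU.
\end{equation}
For $\beta\ne1$ this says that $\varrho\ge A$.

\subsection{The lower bound}

We now prove that $\varrho\le A$ for the parameters \eqref{eps}, including $\beta=1$. Suppose that $\varrho>A$ at some point. Since $\varrho$ is lower semicontinuous and $A$ is continuous, we can assume that this point is generic. We fix it, put $L(x)=d(x,\cS)$, and let $U(x)$ be the regularized upper limit of $r^{-1}\log(|u_r(x)|/r!)$. This function is subharmonic on $\tS\setminus\cS$.

\smallskip\noindent
\emph{The shortest segment.} The minimum of $L$ over the physical nodes is $A$. Let it be attained at $b$, with $\Im b\ge0$. A shortest path from $b$ to $\cS$ meets no other zero of $Y$ on its way, so it is a straight segment. There are two possibilities.
\begin{itemize}
\item It ends at an edge $\mu$ and has length $|w(b)-w(\mu)|$.
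\item It passes through an interior point of a cut, and both of its parts have length $d(\cD,\cN)$. It is then the perpendicular from $b$ to $\mathbb R$ followed by its mirror image, and it has length $2|\Re(w(b)-w(\mu))|$ for an edge $\mu$ of that cut. This occurs only for $\beta\ne1$.
\end{itemize}
By genericity the shortest path is unique. We call it $\gamma$ and call its endpoint $p\in\cS$. From now on we take $w=\int_p^xY\,dx$. Near $\gamma$ we have $L=d(\cdot,p)$, and near $\gamma\setminus\{b\}$ we have $L=|w|$.

\smallskip\noindent
\emph{A bound near $\gamma$.} We claim that
\begin{equation}\label{UL}
U\le-\log L\quad\text{on a neighborhood of }\gamma\text{ with }p\text{ removed}.
\end{equation}
Take a geodesic ray in the upper half-plane that starts at the projection of $b$ onto $\mathbb R$, makes angles at least $\pi/2$ with $\mathbb R$, and passes through $b$. The distance to each real point increases strictly along it. So does $L$, because $L(x)=\min_{y\in\cD}(d(x,y)+L(y))$ in the upper half-plane. Thus $L$ increases strictly along the curve that follows $\gamma$ from $p$ to $b$ and then follows this ray.

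Any $x\ne p$ near $\gamma$ can be joined to this curve along a level line of $L$. So $x$ can be joined to $\infty$ by a path on which $L\ge L(x)$. Let $\Omega$ be a thin neighborhood of that path. Since $L(x)<\varrho$, Proposition~\ref{p:comp}(a) with $\rho$ arbitrarily close to $L(x)$ gives \eqref{UL}.

\smallskip\noindent
\emph{The pole at $p$.} Near $p$ we have $Y\sim Cw^\alpha$ and $|x-x(p)|\asymp|w|^{1-\alpha}$, with $\alpha=1/3$ at an edge and $\alpha=1/2$ at a node. We show by induction, uniformly for nearby $t$, that
\begin{equation}\label{pole}
\frac{u_r}Y\sim\frac{(-1)^rb_r}{w^r},\qquad b_1>0,\qquad b_r=(r-1-\alpha)b_{r-1}+\sum_{i=1}^{r-1}b_ib_{r-i}.
\end{equation}
At an edge, \eqref{rec} gives $u_1\sim-Y'/2Y$, so $b_1=1/6$.

At a node, $u_1-W_1=\ep_2\int_\infty^x\delta_{f_z}W_0(x)\,dz$ is regular by (II). Equation \eqref{loop} gives $YW_1=P_1+\frac12(\ep_1+\ep_2)(V''-Y')$. The right-hand side vanishes at the physical node with the same projection as $p$. Since $Y$ changes sign between the sheets, $W_1$ has the residue $-(\ep_1+\ep_2)$ at $p$. Hence $b_1=(1+\ep_2)/2$, which is positive because $\beta\ne1$ in this case.

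Now let $r\ge2$. Then $G_{r-1}=O(|w|^{2-r}|\log|w||)$. Cauchy's inequality in $t$, on a ball whose radius is a small multiple of $|w|^{1-\alpha}$, shows that $DG_{r-1}/Y^2=o(|w|^{-r})$. Also $P_r/Y^2=o(|w|^{-r})$. Dividing \eqref{rec} by $Y^2$ now gives \eqref{pole}.

All terms in the recursion for $b_r$ are positive, so $b_r\ge b_1\prod_{i=1}^{r-1}(i-\alpha)$. By Lemma~\ref{l:mer}, the functions $w^ru_r/Y$ are holomorphic at $p$. Therefore $U+\log|w|$ extends subharmonically to $p$, and its value there is at least $\limsup r^{-1}\log(b_r/r!)\ge0$. By \eqref{UL} it is nonpositive. The maximum principle gives $U=-\log|w|$ along the interior of $\gamma$. By upper semicontinuity,
\begin{equation}\label{Ub}
U(b)\ge-\log A.
\end{equation}

\noindent
\emph{The node $b$.} The cone angle at $b$ is $4\pi$. Consider the flat circle of radius $\eta$ around $b$, with the angle $\phi\in[-2\pi,2\pi]$ measured from $\gamma$. On this circle, $L=A-\eta\cos\phi+O(\eta^2)$ for $|\phi|\le\pi$, and $L=A+\eta$ otherwise. The mean of $L$ is thus $A+\eta/2+O(\eta^2)$.

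The circle is round in the holomorphic coordinate $\sqrt{w-w(b)}$, and $U$ is subharmonic at $b$. So \eqref{UL} yields
\[
U(b)\le-\log A-\frac\eta{2A}+O(\eta^2),
\]
which contradicts \eqref{Ub}. Hence $\varrho\le A$.

This proves \eqref{core} for $\beta\ne1$. The remaining inequality for $\beta=1$ is proved in Sec.~\ref{s:herm}, independently of the next section.

\section{Integrating over the potential. Free energy}\label{s:free}

\subsection{Shrinking the cuts}

Here we also vary $t_m$, $t_{m+1}$, and the $S_i$. Let $V_\infty$ have nondegenerate minima $x_1<\dots<x_n$. Consider functions holomorphic outside small disks around the $x_i$ and vanishing at infinity. On this space, the planar loop equation with prescribed periods has an invertible linearization at $W_0=0$. So it has a unique small solution, holomorphic in $(V,S)$ near $(V_\infty,0)$. For real $V$ and small positive $S_i$, this solution is regular.

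Remark (III) remains true at $S=0$, where the periods are residues. Hence the proof of Lemma~\ref{l:rough} gives $|\nabla F_r(V,S)|\le C^rr!$ uniformly near $(V_\infty,0)$. The derivatives in $t_m$ and $t_{m+1}$ are included by affine invariance.

Equation \eqref{loop} implies $W_r(\lambda V,S)=\lambda^{1-r}W_r(V,S/\lambda)$. Therefore, for large $\lambda$, the gradient of $V\mapsto F_r(\lambda V,S)$ is bounded by $\lambda^{2-r}C^rr!$. Integrating in $\lambda$, we see that $c_r=\lim_{\lambda\to\infty}F_r(\lambda V,S)$ exists for $r\ge3$, is locally independent of $V$, and satisfies
\begin{equation}\label{small}
|F_r(\lambda V,S)-c_r|\le\lambda^{2-r}C^rr!\qquad\text{for $V$ near $V_\infty$ and large $\lambda$}.
\end{equation}
For given $x_i$ and a given sign of $t_{m+1}$, the admissible $V_\infty$ form a convex set, and whether it is empty does not depend on the $x_i$. So the pairs $(V_\infty,(x_i))$ form a connected set, and $c_r$ is the same for all of them. For $n=1$, the potential $\lambda V$ tends to a quadratic one after an affine change of $x$, so $c_r$ is the Gaussian value.

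\subsection{Completing the proof}

By \eqref{core}, if $A>c$ along a compact path in $\cU$, then $F_r$ changes by $O(r!/c^r)$ along it. Since $A$ is continuous, it is enough to prove \eqref{main} at a generic point. Stretch \emph{all} the cells at this point, obtaining a path $V_\lambda$ along which $A$ does not decrease.

Consider the configurations $(V_\lambda/\lambda,S/\lambda)$, affinely normalized as in Sec.~\ref{s:model}. Their flat coordinate is $\Re w+i\lambda^{-1}\Im w$. The zeros of their $Y^2$ thus have bounded flat diameter, and the lengths of the cuts tend to zero. The distance $d(\cD,\cN)$ is at least $\min|\Re(w(b)-w(\mu))|$, which is positive by genericity.

The zeros of $Y^2$ sum to zero, and its leading coefficient is fixed. Their flat diameter is a continuous homogeneous function of the zeros that vanishes only when they all coincide. Hence the zeros stay bounded, and they converge along a sequence $\lambda\to\infty$.

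In the limit, each cut shrinks to a point $x_i$ that is not a node. The $x_i$ are distinct because nodes separate them. By positivity of the density, they are nondegenerate minima of the limit potential $V_\infty$. So \eqref{small} applies and gives $|F_r(V_\lambda)-c_r|\le\lambda^{2-r}C^rr!$ along this sequence. Choosing $\lambda$ so large that $\lambda/C$ exceeds the initial value of $A$ proves \eqref{main}.

The last assertion of the theorem follows from \eqref{main}, \eqref{core}, and Cauchy's inequality. By Hartogs' lemma, it says that the regularized upper limit of the plurisubharmonic functions $r^{-1}\log(|F_r-c_r|/r!)$ equals $-\log A$ on $\cU$, in the normalization \eqref{eps}. Regularization affects only a null set of real points. So equality holds in \eqref{main} almost everywhere.

\subsection{The quartic example}

Let $V=\frac43x^4$ and $t_0=1$. Then $Y=\frac{16}3(x^2+\frac12)\sqrt{x^2-1}$. The cut has length $2\pi$, and the perpendicular from its midpoint to the node $i/\sqrt2$ has length $\log(2+\sqrt3)$. Therefore
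\[
\Ae=\sqrt{\pi^2+\log^2(2+\sqrt3)}\approx3.41,\qquad\Ab=2\log(2+\sqrt3)\approx2.63.
\]
For all nearby potentials, $R_\beta$ is thus discontinuous at $\beta=1$. For each $\beta\ne1$ and almost every such potential, the coefficients grow exponentially faster than the one-eigenvalue action $\min(1,\beta)\Ae$ would predict.

\section{The exceptional value $\beta=1$}\label{s:herm}

It remains to improve \eqref{upper} to $\varrho\ge\Ae$ when $\ep_1=-\ep_2=1$. Fix $\rho<\Ae$. Now $\cS$ lies only over the edges. So Proposition~\ref{p:comp}(b) applies to the set \eqref{Omega} with $\rho<\rho_1<\Ae$ and small $\rho_2$.

We first interpret its divisibility condition. For $\deg p\le n-2$, the covector $\delta V\mapsto\oint\delta V\,p/\ty$ corresponds to the polynomial $\oint k_x\,p/\ty$. This is the polynomial part of $V'p/\ty$, namely $Mp$. For a variation \eqref{iso} we have $\delta V=a\ty+\mathrm{const}+O(1/x)$, so this covector vanishes on it. Hence, if $M$ divides $D\omega$, then $\partial\omega$ vanishes on $\ker dz$.

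Next we show that \emph{$\min(\varrho,\rho)$ is locally constant on the level sets of $z$}. Take holomorphic coordinates $(y,z)$ near $t^0$. Let $(y_0,z_0)$ be close to $t^0$, and let $c<\min(\varrho(y_0,z_0),\rho)$. Choose $\eta$ so small that $\varrho>c$ for $|y-y_0|\le\eta$, $|z-z_0|\le\eta$. With a small $R>\eta$ independent of $(y_0,z_0)$, put
\[
T=\{\eta\le|y-y_0|\le R,\ |z-z_0|\le\eta\},\qquad
\omega=c\Bigl(1-\frac{|y-y_0|^{2k}}{R^{2k}}\Bigr)\Bigl(1-\frac{|z-z_0|^2}{\eta^2}\Bigr).
\]
Then $\omega<\varrho$ on $\partial T$, and $\partial_y\omega\ne0$ wherever $\omega>0$. By Proposition~\ref{p:comp}(b), $\omega\le\varrho$ on $T$. Letting $k\to\infty$, we obtain $\varrho(y,z_0)\ge c$ for $|y-y_0|<R$. Exchanging the roles of $y$ and $y_0$ proves the claim.

Finally, we move the nodes away from the interiors of the cuts while keeping $z$ fixed. A cell that borders a cut does not meet $\mathbb R$. Otherwise it would be symmetric under conjugation and would contain nearby points on both sides of the cut. This is impossible, since a cell is convex and is disjoint from the cut.

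Stretch only the cells that border the cuts. The $z_i$ are then unchanged, and $\Ae$ stays above $\rho$. So $\min(\varrho,\rho)$ is constant along this path. A shortest path from $\cD$ to $\cN$ either starts at an edge, or leaves a cut perpendicularly and crosses a whole stretched cell. Hence $\Ab>\rho$ for large $\lambda$, and \eqref{upper} gives $\varrho>\rho$ there.

It follows that $\varrho\ge\rho$ at the starting point. Since $\rho<\Ae$ was arbitrary, this proves \eqref{core} for $\beta=1$ and completes the proof of the theorem.

\end{document}
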